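# The cubic vibrating string has free vibrations of every period

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $u_{tt}-u_{xx}+mu\pm u^3=0$, with Dirichlet conditions on $(0,\pi)$, has infinitely many time-dependent $T$-periodic solutions for every $T>0$ and every $m\in\mathbb R$. No arithmetic condition is imposed and no parameter is excluded. Consequently a flat cylinder carries rotating waves of every supersonic angular velocity.

## 1. Introduction

Kübler and Weth [14] construct rotating waves of the nonlinear Klein–Gordon equation for angular velocities $\alpha\le1$. For $\alpha>1$ small divisors appear. Kübler [13] treats the disc for a countable set of velocities, defined by a rationality condition. The same obstruction occurs in the basic problem of the subject, the string

$$u_{tt}-u_{xx}+mu+\varsigma u^3=0,\qquad u(t,0)=u(t,\pi)=0,\qquad u(t+T,x)=u(t,x),\tag{1}$$

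where $\varsigma=\pm1$. Two kinds of results are known for (1).

* **Rational $T/\pi$.** Rabinowitz [15] proved existence for a large class of superlinear nonlinearities. See also Brezis–Coron–Nirenberg [7], Coron [8] and Brezis's survey [6].
* **Cantor sets of periods.** Craig–Wayne [9] treated nonresonant masses. For $m=0$, Bambusi–Paleari [2] and Berti–Bolle [3] obtained sets of measure zero. Gentile–Mastropietro–Procesi [12], Berti–Bolle [4] and Baldi–Berti [1] obtained sets of positive, and asymptotically full, measure. Rescaling then gives almost every $T$ when $m=0$, but only a meagre set of $T$.

Ficek and Maliborski [10] found a web of resonant branches, which suggested to them that solutions exist for every frequency. Their computer-assisted proof [11] concerns a rational frequency. We remove all restrictions on the period.

**Theorem 1.** *For every $T>0$, $m\in\mathbb R$ and $\varsigma=\pm1$, problem (1) has a sequence of real, continuous, time-dependent solutions whose sup norms tend to infinity.*

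The equation holds in the sense of distributions. We claim neither higher regularity nor that $T$ is the minimal period.

**Corollary 2.** *For every $\alpha>1$ and $m\in\mathbb R$, the Dirichlet problem for $v_{tt}-\Delta v+mv=\pm v^3$ on the cylinder $(\mathbb R/2\pi\mathbb Z)\times(0,\pi)$ has infinitely many nonstationary continuous rotating waves $v=w(\vartheta+\alpha t,x)$.*

Indeed, take $T=2\pi/\sqrt{\alpha^2-1}$ and $w(\vartheta,x)=u(\vartheta/\sqrt{\alpha^2-1},x)$. The disc is not treated here.

**Method.** We subtract the mean potential from the nonlinearity, as in Wick ordering [5]. Plane waves in widely separated directions then barely interact, and the effective mass becomes a free parameter. The price is one scalar equation, which we solve exactly by infinitely many discrete choices of plane waves. This step is in the spirit of convex integration.

## 2. Reformulation

If $u$ solves the equation with mass $m/g^2$, where $g\in\mathbb N$, then $g\,u(gt,gx)$ solves it with mass $m$. It therefore suffices to prove the following statement for $T=2\pi$ and for irrational $T/\pi$. For the other rational $T/\pi$, use the case $2\pi$ and take $g$ with $gT\in2\pi\mathbb Z$.

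> $(*)$ For all sufficiently small $|m|$, (1) has a time-dependent continuous solution, with sup norm bounded below independently of $m$.

We work with functions that are $2\pi$-periodic in $x$. We write $\langle\cdot\rangle$ for the mean, and use normalized $L^p$ norms. A function is *symmetric* if it is real, odd under $(t,x)\mapsto(-t,-x)$, and even in $t$. Symmetric functions satisfy the boundary conditions.

For $T=2\pi$, $(*)$ follows from the classical argument of [7, 8]. Use symmetric functions whose modes $e^{i(l_1t+l_2x)}$ have $l_1$ odd and $l_2$ even. For $|m|\le1/2$, the multiplier $D=\varsigma(l_1^2-l_2^2-m)^{-1}$ has symbol in $\ell^{4/3}$. By Hausdorff–Young it is compact from $L^{4/3}$ to $C^0$. Let $v$ maximize $\langle vDv\rangle$ on the unit ball of $L^{4/3}$. A nonzero multiple $u$ of $Dv$ solves $u=Du^3$, and $\|u\|_\infty^2\ge1/2$.

From now on $\omega=2\pi/T$ is irrational. Label $e^{i(l_1\omega t+l_2x)}$ by

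$$k=(\xi,\eta)=(\omega l_1+l_2,\ \varsigma(\omega l_1-l_2)),\qquad Q(k)=\xi\eta .$$

These labels form a lattice $\Lambda$ with no nonzero point on either axis. Let $\Delta$ denote its covolume. Time reversal gives a map $k\mapsto k^*$ which preserves $Q$ and exchanges $|\xi|$ and $|\eta|$.

Regard $Q$ as a Fourier multiplier and rename $\varsigma m$ as $m$. Then (1) becomes $(m-Q)u+u^3=0$. This is equivalent to the system

$$(\mu-Q)u+N(u)=0,\qquad N(u):=u^3-3\langle u^2\rangle u,\tag{2}$$

$$\sigma:=\mu-m-3\langle u^2\rangle=0.\tag{3}$$

To *normalize at* $y>0$ means to divide $\Lambda$ and $u$ by $\sqrt y$, and $\mu,m$ by $y$. After a normalization independent of $m$, we shall solve (2) and (3) with $\mu$ near $1$. The lower bound in $(*)$ then follows from (3).

Continued fractions give infinitely many primitive $p\in\Lambda$ with $0<Q(p)\le\Delta$. Let $\Lambda_1$ be one of the sets $\{l_1\text{ odd}\}$, $\{l_2\text{ odd}\}$, chosen to contain infinitely many of them. All unknowns will have spectrum in $\Lambda_1$, a property preserved by $N$.

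A *line* is a set $\ell=\mathbb Zp$ with $p\in\Lambda_1$ primitive. Functions with spectrum on $\ell$ depend on a single angle $\theta$, and $Q$ acts on them as $-Q(p)\partial_\theta^2$. If $Q(p)>0$, put $n_\ell=Q(p)^{-1/2}$.

In §§3–5, constants $C$ depend only on a lower bound for $\Delta$, unless stated otherwise.

## 3. The lattice

A nonzero $p\in\Lambda$ is *minimal* if the rectangle $|\xi|\le|\xi(p)|$, $|\eta|\le|\eta(p)|$ contains no lattice points except $0,\pm p$. We recall the classical facts of continued fraction theory. Up to sign, the minimal vectors form a sequence $(p_i)_{i\in\mathbb Z}$. The numbers $\xi_i=|\xi(p_i)|$ increase, the numbers $\eta_i=|\eta(p_i)|$ decrease, and

$$\xi_{i+2}\ge2\xi_i,\qquad \eta_{i+2}\le\eta_i/2,\qquad \Delta/2\le\xi_{i+1}\eta_i\le\Delta .$$

Moreover,

$$k\in\Lambda,\quad|\xi(k)|<\xi_{i+1},\quad|\eta(k)|<\eta_i\quad\Longrightarrow\quad k=0.\tag{4}$$

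Every primitive $p$ with $|Q(p)|<\Delta/2$ is minimal, since nonzero determinants of lattice vectors have modulus at least $\Delta$.

Define *heights* by $h_0=0$ and

$$h_{i+1}-h_i=1+\min\{\log(\Delta/|Q(p_i)|),\ \log^+\Delta\}.$$

For $k\neq0$ define $i=i(k)$ by $\xi_i\le|\xi(k)|<\xi_{i+1}$. If $p$ is primitive, its nonzero multiples and its line are given the height $h_{i(p)}$. Write $h(\ell)$ for the height of $\ell$. The *level* of $\ell$ is $|\ell|=\max(|h(\ell)|,|h(\ell^*)|)$.

**Lemma 3.** *Let $M\ge2$.*

*(a) Suppose three or four nonzero lattice vectors with $|Q|\le M$ have sum zero, are not all collinear, and no two of them have sum zero. Then $M\ge\Delta/36$, and their heights differ by at most $C_0\log M+C$, with $C_0$ absolute.*

*(b) For each $i$, at most $CM\log M$ primitive vectors $p$ have $i(p)=i$ and $|Q(p)|\le M$.*

*(c) For lines with $|Q(p)|\le2$, the sum $h(\ell)+h(\ell^*)$ is bounded in terms of $\Lambda$.*

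*Proof.* (a) Add together the vectors that are collinear. This gives at most four nonzero, pairwise noncollinear vectors with $|Q|\le9M$ and sum zero. Any two of them, with $|\xi|\ge|\xi'|$, satisfy $\Delta\le|\xi\eta'-\xi'\eta|\le9M(|\xi/\xi'|+1)$. If $M<\Delta/36$, the largest $|\xi|$ exceeds three times each of the others, which is impossible.

Define $i'=i'(k)$ by $\eta_{i'}\le|\eta(k)|<\eta_{i'-1}$. By (4), $i'(k)\le i(k)$. If $k$ is a multiple of $p$, the interval $[i'(k),i(k)]$ contains $i(p)$. We have $\xi_i/\xi_{i'+1}\le2M/\Delta$ and $h_{r+1}-h_r\le1+\log(2\xi_{r+1}/\xi_r)$. Hence

$$h_{i(k)}-h_{i'(k)}\le C_0\bigl(1+\log^+\Delta+\log^+(M/\Delta)\bigr).\tag{5}$$

Suppose the intervals of our vectors split into two nonempty groups, one with $i\le a$ and one with $i'\ge a+10$. The sum of the first group has $|\xi|<3\xi_{a+1}$. It is minus the sum of the second group, so it has $|\eta|<3\eta_{a+9}$. By (4) it vanishes, contrary to the hypothesis. The bound on heights now follows from (5) and $\Delta\le36M$.

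(b) If $p\ne\pm p_i$, then $|\xi(p)|\eta_i+\xi_i|\eta(p)|\ge\Delta$. So either $|\xi(p)|\ge\xi_{i+1}/2$ or $|\xi(p)|\le2M\xi_i/\Delta$. This leaves $O(\log M)$ dyadic ranges of $|\xi|$. The vectors in each range lie in a centred rectangle of area $8M$. That rectangle contains $O(1+M/\Delta)$ primitive vectors, because angularly consecutive ones span disjoint triangles of area at least $\Delta/2$.

(c) For some integer $a$ we have $p_i^*=\pm p_{a-i}$ for all $i$. Thus $i(k^*)=a-i'(k)$, and $h_{a-i}+h_i$ is bounded. Apply (5). ∎

Let $\Sigma$ be the closed set of limits of $Q(k)$ along sequences of distinct points $k\in\Lambda_1$.

**Lemma 4.** *Given $\varepsilon>0$ and $\beta_0>1$, one of the following holds.*

**(A)** *After a normalization, every $\lambda$ near $1$ is a limit of values $Q(k)$, $k\in\Lambda_1$, on lines with $|\ell|\to\infty$ and $n_\ell\le e^{\varepsilon|\ell|}$.*

**(B)** *After a normalization, the $n_\ell$ are bounded, $1\in\Sigma$, and $\Sigma$ misses some interval $(1,1+y)$.*

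**(C)** *For every small $\varepsilon_0>0$ there are normalizations, with arbitrarily large $\Delta$, such that*
$$\sum_{\ell:\ 0<Q(p)\le2}n_\ell^{-1/2}\le\varepsilon_0 ,$$
*and one of these lines contains a point $k_0=j_0p$ with $Q(k_0)=1/\beta_0$, where $j_0$ is odd and $1\le j_0\le(\log\Delta)^3$.*

*Proof.* We consider only lines with $Q(p)>0$. Suppose first that $\inf Q(p)>0$. By the choice of $\Lambda_1$, the set $\Sigma\cap(0,\infty)$ is nonempty. If it has an interior point, normalize there to obtain (A). Otherwise normalize at a positive left endpoint of a gap of $\Sigma$ to obtain (B).

Now suppose $\inf Q(p)=0$. Let $Z(y,y_0)\le\infty$ count the lines with $y\le Q(p)\le y_0$, and put
$$\zeta(y_0)=\limsup_{y\to0}Z(y,y_0)/\log(1/y).$$
The function $\zeta$ is nondecreasing, and is constant below any point where it is finite.

If $\zeta$ never vanishes, then $\zeta>c_1$ for some $c_1>0$. Normalize so that $c_1\varepsilon\log\Delta\ge3$ and $\Delta>2$. Lines with $Q(p)\le1$ have minimal generators, and their heights are separated by at least $\log\Delta$. For any $y_0\le1$ there are arbitrarily small $y$ with $Z(y,y_0)\ge c_1\log(1/y)$. One of the lines counted has $\varepsilon|\ell|\ge\log(1/y)$, and so $y_0^{-1/2}\le n_\ell\le e^{\varepsilon|\ell|}$. The values $j^2/n_\ell^2$, $j$ odd, become dense as $y_0\to0$. This is (A).

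Finally suppose $\zeta(y_0)=0$. Dyadic summation gives $\sum_{Q(p)\le y}(Q(p)/y)^{1/4}=o(\log(1/y))$. Hence the function $f(x)=\sum_{Q(p)\le4x}(Q(p)/x)^{1/4}$ satisfies
$$\int_y^{y_0/4}f(x)\,\frac{dx}{x}=o(\log(1/y)).$$
So $f(x_1)\le\varepsilon_0$ for arbitrarily small $x_1$. Let $q$ be the largest value $Q(p)\le4x_1$. Choose $x\le x_1$ with $\sum_{Q(p)\le q}(Q(p)/x)^{1/4}=\varepsilon_0$. Then
$$\varepsilon_0^{-4}\le x/q\le\varepsilon_0^{-4}\log^4(1/q).$$
Choose an odd $j_0$ with $x\le\beta_0j_0^2q\le2x$, and normalize at $\beta_0j_0^2q$. This is (C). ∎

## 4. Elimination of the nonresonant modes

Put $\delta_0=\min(1,\Delta^2)/100$ and $\delta=\min(1,\Delta^{-1/10})$. Let $\chi(Q)$ be a smooth cutoff, equal to $1$ for $|Q-1|\le\delta_0$ and supported in $|Q-1|\le2\delta_0$. For complex $\mu$ with $|\mu-1|<\delta_0/2$, set

$$G=\frac{1-\chi^2}{\mu-Q},\qquad S=\{k\in\Lambda_1:|Q(k)-1|\le2\delta_0\}.$$

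A line is *resonant* if it meets $S$. Let $E_\ell$ be the space of functions with spectrum in $S\cap\ell$. Its dimension is $O(n_\ell)$.

*Block $i$* consists of the points of $\Lambda_1$ of height $h_i$. By Lemma 3(b), it contains boundedly many resonant lines. Let $\Pi_i$ and $\Pi_\ell$ be the Fourier projections onto block $i$ and line $\ell$. Take a smooth dyadic partition $1=\sum_{M=1,2,4,\dots}\varphi_M(Q)$. For $v$ with spectrum in a block, define

$$\|v\|=\sum_MM^{1/5}\|\varphi_Mv\|_\infty .$$

We claim that

$$\|\varphi_MG\Pi_if\|_\infty\le CM^{-2/5}\|f\|_\infty.\tag{6}$$

The projection $\Pi_\ell$ is an average of translations. On a line, $\varphi_MG$ has $L^\infty$ operator norm $O(1/M)$, because the $L^1$ norm of the kernel of a one-dimensional symbol is invariant under dilation. This handles the boundedly many lines of the block with $|Q(p)|<1$. By Lemma 3(b), the other lines contain $O(\sum_\kappa M\kappa^{-2}\log2M)=O(M\log 2M)$ points with $|Q|\le2M$. For those, use Cauchy–Schwarz. This proves (6).

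The same argument shows that $G$ and $\chi$ are uniformly bounded on $L^\infty$ of a line, and that $\|\cdot\|$ is uniformly equivalent to the sup norm on $E_\ell$.

Polarize $N$ as
$$N(v_1,v_2,v_3)=v_1v_2v_3-\langle v_1v_2\rangle v_3-\langle v_1v_3\rangle v_2-\langle v_2v_3\rangle v_1 .$$

**Lemma 5.** *There is an absolute $c>0$ with the following property. If $v_r$ has spectrum in block $i_r$, and $d$ is the diameter of $\{h_{i_0},\dots,h_{i_3}\}$, then*
$$\|G\Pi_{i_0}N(v_1,v_2,v_3)\|\le Ce^{-3cd}\|v_1\|\|v_2\|\|v_3\|.$$
*If $d\ne0$, there is an additional factor $\delta$. The same holds with $\chi$ in place of $G$.*

*Proof.* Decompose the output and the three inputs dyadically, and let $M$ be the largest of the four parameters. By (6) and the definition of the norm, the terms with $M\ge M_*$ contribute at most $CM_*^{-1/5}\prod\|v_r\|$.

If $d\neq0$, the four frequencies are not collinear. If they cancel in pairs, their coefficient in $N$ is $1-1=0$. Otherwise Lemma 3(a) gives $CM\ge\max(\Delta,e^{d/C_0})$. ∎

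Let $b=(b_\ell)$, $b_\ell\in E_\ell$, be summable data with $\sup\|b_\ell\|<R$, where $R$ is small. We identify $b$ with $\sum b_\ell$. Distinct heights are at least $1$ apart. So by Lemma 5, the equation

$$u=\chi b-GN(u)\tag{7}$$

is solved by contraction in the norm $\sup_i\|\Pi_iu\|$, and $u$ is analytic in $(\mu,b)$. Define

$$F=(\mu-Q)b+\chi N(u),\qquad F_\ell=\Pi_\ell F .$$

Then $(\mu-Q)u+N(u)=\chi F$. **Thus zeros of $F$ solve (2).** We write $\partial_\ell$ for differentiation in $b_\ell$, and record four properties.

**Locality.** The linearization of (7) is also a contraction with exponential weights in the height. Hence

$$\|\Pi_i(u(b)-u(b'))\|\le C\sum_\ell e^{-c|h_i-h(\ell)|}\|b_\ell-b'_\ell\|.\tag{8}$$

Terms with $\ell$ outside block $i$ carry an additional factor $\delta$. The same estimates hold for $F$ and, by Cauchy's inequalities on smaller domains, for its derivatives. In particular $\sum_i\|\Pi_iu\|\le C\sum\|b_\ell\|$, so $u$ is continuous.

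**Conservation of frequency.** The Taylor coefficients of $u$ are determined recursively by (7). Inputs of frequencies $k_1,\dots,k_L$ contribute only at the frequency $\sum k_r$. Symmetric data give symmetric $u$ and $F$. Also

$$F=(\mu-Q)b+\chi N(\chi b)+O(\sup\|b_\ell\|^5).\tag{9}$$

**Self-adjointness.** For real data, $\partial_bF=\mu-Q+\chi N'(u)(1+GN'(u))^{-1}\chi$ is symmetric for the $L^2$ product.

**One line.** Data on a single line produce $u$ and $F$ on that line. More generally, for a small $\pi$-periodic potential $V(\theta)$, define on one line

$$F^V(b)=(\mu-Q)b+\chi(VY+N(Y)),\qquad Y=\chi b-G(VY+N(Y)).$$

Thus $F^0$ is the restriction of $F$ to data on that line. If a small function $Y$ solves $(\mu-Q+V)Y+N(Y)=0$, then $b=\chi Y$ is a zero of $F^V$. With $\mathcal L=\mu-Q+V+N'(Y)$, substitution shows that

$$(F^V)'(\chi Y)^{-1}=\chi\mathcal L^{-1}\chi+G\tag{10}$$

whenever $\mathcal L$ is invertible.

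We also need two selection rules.

**Lemma 6.** *(a) If $k,k',k''\in S$ and $k'-k''=2k$, then the three vectors are collinear.*

*(b) Let $\ell$ be a line with $n=n_\ell$ large. Consider at most $\sqrt n+4$ vectors, each lying either in $S\cap\ell$, or off $\ell$ with $|Q|\le C$. If exactly one or exactly three lie on $\ell$, their sum is nonzero.*

*Proof.* (a) Write $k'=k+d$ and $k''=-k+d$. Then $|Q(d)|\le4\delta_0$. Also $B=\xi(k)\eta(d)+\eta(k)\xi(d)$ satisfies $|B|\le2\delta_0$. Thus $\det(k,d)^2=B^2-4Q(k)Q(d)\le18\delta_0<\Delta^2$.

(b) Apply a map $(\xi,\eta)\mapsto(s\xi,\eta/s)$ that takes $p$ to $(1/n,1/n)$. Every lattice vector then satisfies $\xi-\eta\in n\Delta\mathbb Z$. Off $\ell$ this difference is nonzero, so $|Q|\le C$ forces $\min(|\xi|,|\eta|)\le C/(n\Delta)$. A sum of $L$ such vectors therefore satisfies

$$\operatorname{dist}(\xi,n\Delta\mathbb Z)\le CL/(n\Delta).\tag{11}$$

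On the other hand, a sum of one or three points of $S\cap\ell$ has $1/2\le|\xi|\le4$. ∎

We use (b) as follows. In a Taylor series that conserves frequency, consider the terms having exactly one, or exactly three, frequencies on $\ell$, counting the output. They vanish up to degree $\sqrt n$ in the variables other than $b_\ell$. By Cauchy's inequalities, on half the domain their sum is $O(2^{-\sqrt n})$ times the bound for the series. We call such terms *negligible*.

## 5. Plane waves

For $0\le\nu\le1/2$ put

$$K=\int_0^{\pi/2}\frac{ds}{\sqrt{1-\nu\sin^2s}},\qquad K_1=\int_0^{\pi/2}\frac{\cos^2s\,ds}{\sqrt{1-\nu\sin^2s}},\qquad\Omega=\frac{2K}\pi .$$

Let $W(\phi)=\sqrt{2\nu}\,\Omega\operatorname{cn}(\Omega(\phi-\pi/2)\,|\,\nu)$. This function is odd, satisfies $W(\phi+\pi)=-W(\phi)$, and solves
$$W''+\tilde\beta W+W^3=0,\qquad \tilde\beta=(1-2\nu)\Omega^2.$$
Since $\langle W^2\rangle=2\nu\Omega^2K_1/K$, we obtain

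$$W''+\beta W+N(W)=0,\qquad\beta=4\pi^{-2}K\bigl((1-2\nu)K+6\nu K_1\bigr)=1+\tfrac32\nu+O(\nu^2).$$

Both $K$ and $K_1$ increase, and $6K_1\ge3\pi/2>\sqrt2\pi\ge2K$. Hence $\beta'(\nu)>0$.

The analytic function $\beta-6\langle W^2\rangle=\Omega^2(1-2\nu-6\nu K_1/K)$ is positive at $0$ and negative at $1/2$. Fix a point $\nu_0\in(0,1/2)$ where it changes sign from positive to negative. **We apply Lemma 4 with $\beta_0=\beta(\nu_0)$ and $\varepsilon=10^{-5}c$.**

Let $k=jp\in\Lambda_1$ with $j>0$, let $\lambda=Q(k)$ be comparable to $1$, and let $\mu/\lambda=\beta(\nu)$. Then
$$U_k=\sqrt\lambda\,W(j\theta)$$
solves (2). Let $U_k^*$ be its time reversal. When $\ell\neq\ell^*$,

$$s(\mu,\lambda):=3\langle(U_k+U_k^*)^2\rangle=6\lambda\langle W^2\rangle=4(\mu-\lambda)+O((\mu-\lambda)^2).\tag{12}$$

The function $s$ is analytic up to $\mu=\lambda$.

The next lemma is a quantitative form of a standard nondegeneracy argument; compare [1].

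**Lemma 7.** *Let $\nu>0$ stay away from $1/2$. On odd functions of $\theta$, the operator $\mathcal L=\mu-Q+N'(U_k)$ is invertible, and*
$$\|\mathcal L^{-1}f\|_\infty\le C\,\frac{(1+j(\mu-\lambda))^2}{\mu-\lambda}\,\|f\|_2 .$$

*Proof.* In the variable $\phi=j\theta$, we have $\lambda^{-1}\mathcal L=\mathcal H-6\langle W\,\cdot\,\rangle W$. Here $\mathcal H=\partial_\phi^2+\tilde\beta+3W^2$, with Dirichlet conditions on $[0,\pi j]$.

Differentiate the odd solutions of $w''+\tilde\beta w+w^3=0$ with respect to the initial velocity, keeping $\tilde\beta$ fixed. This gives a solution of $\mathcal Hy=0$ with $y(0)=0$, $y'(0)=1$ and
$$y(\phi+\pi)=-y(\phi)+T_0'W'(\phi).$$
Here $T_0'$ is the derivative of the half-period, and the period integral gives $-T_0'\asymp\sqrt\nu$. Hence $|y|\le C(1+j\nu)$ on $[0,\pi j]$, and $|y(\pi j)|\asymp j\nu$. The Green function is $-y(\phi_<)y(\pi j-\phi_>)/y(\pi j)$. Therefore $\|\mathcal H^{-1}f\|_\infty\le C\nu^{-1}(1+j\nu)^2\|f\|_1$.

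Next, $\mathcal H\partial_\nu W=-\tilde\beta'W$. Thus $\tilde\beta'\neq0$ for $\nu>0$, and $\tilde\beta'(0)=-3/2$. It follows that $\|\mathcal H^{-1}W\|_\infty\le C\nu^{-1/2}$, and that
$$1-6\langle W\mathcal H^{-1}W\rangle=\beta'/\tilde\beta'$$
is bounded away from zero. The rank-one inversion formula completes the proof, since $\nu\asymp\mu-\lambda$. ∎

## 6. Cases (A) and (B)

In this section the normalized lattice is fixed, and constants may depend on it. Assume $|m|\le1/2$. Fix a small $s_*>0$, and let $L_0$ be large. For a resonant line put

$$L(\ell)=\max(L_0,|\ell|),\qquad P_\ell=\max(e^{\varepsilon L(\ell)},n_\ell).$$

Call $\ell$ *thick* if $n_\ell>e^{\varepsilon L(\ell)}$, and *thin* otherwise.

A *list* consists of a compact interval $I\subset[1-s_*,1+s_*]$ and points $k_1,\dots,k_H\in\Lambda_1$ on thin lines of levels $L_1,\dots,L_H$. We require

$$L_1\ge L_0,\qquad L_{r+1}\ge3L_r,\qquad e^{-\varepsilon L_r}\le\mu-Q(k_r)\le s_*\quad(\mu\in I).$$

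Its data are $b^0=\sum_r\chi(U_{k_r}+U_{k_r}^*)$. Each $\chi U_{k_r}$ is a single sine, with amplitude $\alpha_r(\mu)\asymp\sqrt{\mu-Q(k_r)}$ and $\alpha_r'\asymp1/\alpha_r$.

Partition the resonant lines into groups $\Gamma$ of three types:

1. for each $r$, the two *wave lines*, through $k_r$ and $k_r^*$;
2. for each $r$, all other thin lines whose level is within $L_r/10$ of $L_r$;
3. each remaining pair $\{\ell,\ell^*\}$.

Put $P_\Gamma=\max_{\ell\in\Gamma}P_\ell$. Then $P_\ell\ge P_\Gamma^{9/11}$ for $\ell\in\Gamma$, and the data on $\Gamma$ form a space of dimension at most $P_\Gamma^2$.

**Proposition 8.** *Each list determines symmetric data $z(\mu)$, continuous on $I$, with $\|z_\ell\|\le P_\ell^{-100}$. It also determines self-adjoint matrices $A_\Gamma(\mu)$ with the following properties.*

*(i) Call $\mu$ good if, for every $\Gamma$, all eigenvalues of $A_\Gamma(\mu)$ have modulus greater than $P_\Gamma^{-5}$. At good $\mu$, $F(b^0+z)=0$.*

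*(ii) The condition for $\Gamma$ fails on a set of measure at most $4P_\Gamma^{-3}$. It never fails for groups of type 1.*

*Proof.* At first treat $\mu$, the $\alpha_r$ and $z$ as independent complex variables, with $|\alpha_r|$ at most a small constant and
$$\|z\|_*:=\sup P_\ell^{100}\|z_\ell\|\le2 .$$
Let $z^\Gamma$ be $z$ with its components in $\Gamma$ deleted. Define $A_\Gamma$ and $g_\Gamma$ by

$$A_\Gamma=\partial_\Gamma F_\Gamma(b^0+z^\Gamma),\qquad F_\Gamma(b^0+z)=(F^0(b^0_\ell))_{\ell\in\Gamma}+A_\Gamma z_\Gamma+g_\Gamma .$$

The first term on the right vanishes when $\alpha_r=\alpha_r(\mu)$.

*Step 1: $\|g_\Gamma\|\le P_\Gamma^{-150}$.* The Taylor remainder in $z_\Gamma$ is $O(P_\Gamma^{-160})$. It remains to estimate $F_\ell(b^0+z^\Gamma)-F^0(b^0_\ell)$ for $\ell\in\Gamma$. If $\ell$ is thick, this is negligible by Lemma 6(b).

If $\ell$ is thin, delete all data at height distance greater than $L(\ell)/50$ from $\ell$. By locality the error is $O(P_\ell^{-200})$. At most one wave line remains, and the remaining components of $z$ are $O(P_\ell^{-98})$. Expand in these components. The constant term is $F^0(b^0_\ell)$, and the quadratic remainder is $O(P_\ell^{-196})=O(P_\Gamma^{-160})$.

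Consider the term linear in $z_{\ell'}$, where $\ell'\notin\Gamma$. By conservation of frequency, it vanishes if no wave line remains, or if $\ell$ or $\ell'$ is that wave line. Otherwise both levels are within $L_r/10$ of the level $L_r$ of the wave. Then $\Gamma$ has type 2 and $\ell'$ is thick, so the term is negligible by Lemma 6(b).

*Step 2: construction of $z$.* Set $\alpha_r=\alpha_r(\mu)$ with $\mu\in I$, and restrict to symmetric data. Put $\psi_\Gamma(t)=t/\max(t^2,P_\Gamma^{-10})$, and consider the system

$$z_\Gamma=-\psi_\Gamma(A_\Gamma)g_\Gamma.\tag{13}$$

On self-adjoint matrices, $\psi_\Gamma$ has Lipschitz constant $P_\Gamma^{10}$ in the Hilbert–Schmidt norm. Changes of norm raise this to at most $P_\Gamma^{20}$.

By Cauchy's inequalities, the derivatives of $g_\Gamma$ and $A_\Gamma$ in $z$ (for the norm $\|\cdot\|_*$), in $\mu$, and in each $\alpha_r$ are $O(P_\Gamma^{-150})$ and $O(1)$ respectively. The waves with $e^{\varepsilon L_r}\le P_\Gamma^2$ have $\sum\alpha_r'\le CP_\Gamma^2$. For the other waves, locality bounds the $\alpha_r$-derivatives by $Ce^{-cL_r/3}$. So the total $\mu$-derivatives at fixed $z$ are $O(P_\Gamma^{-148})$ and $O(P_\Gamma^2)$.

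For large $L_0$, the right side of (13) therefore maps the ball $\|z\|_*\le1$ to itself and is $\frac12$-Lipschitz in both $z$ and $\mu$. Its unique fixed point is $1$-Lipschitz in $\mu$. At good $\mu$ we have $\psi_\Gamma(A_\Gamma)=A_\Gamma^{-1}$, which proves (i).

*Step 3: eigenvalues.* Let $\Gamma$ have type 1. By locality, $A_\Gamma$ is within $O(P_\Gamma^{-98})$ of the derivative of $F^0$ at the wave. By (10) and Lemma 7, its inverse is $O(P_\Gamma^2)$.

For the other types, consider the row of $A_\Gamma-(\mu-Q)$ belonging to a line $\ell$. Its explicit $\mu$-derivative is $O(s_*)$ by (9). Its derivative through $z$ is $O(e^{-100\varepsilon L_0})$. A wave whose level differs from $|\ell|$ by more than $L_r/10$ contributes $O(e^{\varepsilon L_r-cL_r/10})$.

At most one index $r$ is left. Delete all data except the nearer of its two waves. This changes the row, and its $\alpha_r$-derivative, by $O(e^{-80\varepsilon L_r})$. Off the wave line, the term quadratic in $\alpha_r$ only couples points of $S$ that differ by twice the frequency of the wave. It therefore vanishes, by Lemma 6(a). By (9), the row is

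$$O(\alpha_r^4)+O(e^{-80\varepsilon L_r}),\tag{14}$$

and this wave contributes $O(\alpha_r^2)+O(e^{-79\varepsilon L_r})$ to its $\mu$-derivative.

Thus $dA_\Gamma/d\mu-\mathrm{Id}$ has operator norm at most $1/2$ for the norm $\sup_\ell\|\cdot\|$, at almost every $\mu$. It is self-adjoint, so its $L^2$ norm, which equals its spectral radius, is also at most $1/2$. Each eigenvalue of $A_\Gamma$ therefore increases at rate at least $1/2$. This proves (ii). ∎

For a list, let $u(\mu)$ be the function (7) with data $b^0+z(\mu)$, and let $\sigma(\mu)$ be its deficit (3). Both are continuous on $I$. The Fourier coefficient of $u$ at $k_1$ has modulus $\alpha_1/2+O(e^{-100\varepsilon L_1})$. Since $k_1$ has high level, its time frequency is nonzero. The solutions below are therefore time-dependent.

### Case (A)

We first describe the effect of adding a wave. Fix a list, a compact interval $I'\subset I$, and $\lambda$ with $0<\mu-\lambda<s_*$ on $I'$. Append a point $k$ from a sequence given by (A), so that $Q(k)\to\lambda$ and its level tends to infinity. Use primes for the new list.

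Each fixed old group is eventually a group of the new list. By locality, any coordinatewise limit of $z'(\mu)$ solves the old system (13). Hence $z'\to z$, uniformly on $I'$ by the Lipschitz bound. The convergence holds in the norm $\sum\|z_\ell\|$ by domination, and $A'_\Gamma\to A_\Gamma$ for each fixed group. By (8),

$$\|u'-u-U_k-U_k^*\|_\infty\to0,\qquad\sigma'\to\sigma-s(\mu,\lambda),\tag{15}$$

uniformly on $I'$. The groups meeting levels above $L$ exclude a set of measure at most $4\sum_{|\ell|>L}P_\ell^{-3}$. This tends to zero as $L\to\infty$, independently of the list. So the measure of the old good parameters in $I'$ that cease to be good tends to zero.

Start with the empty list on $[1-s_*,1+s_*]$. For large $L_0$ it has a compact set $\mathcal K$ of good parameters of positive measure, and $\sigma=\mu-m>0$.

Given a list and such a set $\mathcal K$ on which $\sigma>0$, choose a density point $\mu_*\in\mathcal K$. By (12) we can choose $\lambda$ with
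$$s(\mu_*,\lambda)=\min(\sigma(\mu_*)/2,\ s_*).$$
Take a sufficiently short interval $I'$ around $\mu_*$, and add a sufficiently distant wave. We obtain a compact set $\mathcal K'\subset\mathcal K$ of positive measure, consisting of good parameters for the new list. By (15), on $\mathcal K'$ we have

$$0.9\le\frac{\sigma-\sigma'}{\min(\sigma/2,s_*)}\le1.1,\qquad\|u'-u\|_\infty\le C\sqrt{\sigma-\sigma'}.$$

Iterate, and take $\mu$ in the intersection of the nested compact sets. At this $\mu$ the deficits tend to zero, eventually geometrically. The corresponding solutions of (2) therefore converge uniformly. Their limit solves (2) and (3).

### Case (B)

For large $L_0$ there are no thick lines. For a fixed number $H$ of waves, (8) gives

$$\sigma(\mu)=\mu-m-\sum_{r=1}^Hs(\mu,Q(k_r))+O_H(e^{-\varepsilon L_0}).\tag{16}$$

For large $H$, the function $\mu-m-Hs(\mu,1)$ has a simple zero $\mu_H$ with $\mu_H-1\asymp1/H$. These zeros are distinct and lie outside $\Sigma$. We now choose a list with $H$ large but fixed, and with $L_0$ arbitrarily large.

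Suppose first that $\mu_H\notin Q(\Lambda_1)$ for arbitrarily large $H$, and fix such an $H$. Take a small fixed interval $I$ around $\mu_H$, at positive distance from $Q(\Lambda_1)$. Take $H$ distant waves with $Q(k_r)$ sufficiently close to $1$.

Otherwise every $\mu_{H'}$ with $H'$ large is a value of $Q$. Fix a large $H$. Only $O(L)$ points of $S$ lie on lines of level at most $L$. So for large $M$ there is a point $k_1$, of level $L_0\ge M/C$, with $Q(k_1)=\mu_{H'}$ for some $H'\in[M,2M]$. Choose the other $H-1$ waves with $Q(k_r)=1+o(1/M)$. The main term of (16) then has a simple zero at distance $\asymp_H1/M$ from $\mu_H$. Centre $I$ at this zero, with radius half that distance. Since $\mu_H$ is isolated in $Q(\Lambda_1)$, the interval $I$ is at distance at least $1/(C_HL_0)$ from $Q(\Lambda_1)$.

In both cases (16) shows that $\sigma$ changes sign on $I$. Moreover, every $\mu\in I$ is good:

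* For type 3, locality gives $A_\Gamma=\mu-Q+O(e^{-\varepsilon L_0})$, while $|\mu-Q|\ge1/(C_HL_0)$.
* For type 2, (14) gives $A_\Gamma=\mu-Q+O(H^{-2})$. Here $|\mu-Q|\ge1/(CH)$, because values of $Q$ at high levels are close to $\Sigma$.

A zero of $\sigma$ in $I$ therefore gives a solution of (2) and (3).

## 7. Case (C)

Here one large wave nearly solves (3). We put a small wave on every other resonant line, and use the choice of its wave number to correct the error.

Let $I_0$ be a short interval centred at $1$. In this section, $o(1)$ denotes a quantity that is made uniformly small by choosing first $I_0$ short, then $\varepsilon_0$ and $|m|$ small, and finally $\Delta$ large. In particular $\delta j_0^{10}=o(1)$.

Each block contains at most one line with $|Q(p)|<\Delta/2$. No resonant line equals its time reversal, since the two such directions have $|Q(p)|$ proportional to $\Delta$.

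### 7.1 Including the large wave

Let $\ell_0$ be the line of $k_0$. The norm $\|U_{k_0}\|$ is bounded independently of $j_0$. On the blocks of $\ell_0$ and $\ell_0^*$, replace $\chi$ by $\chi_0(Q/M_0)$, where $\chi_0$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Enlarge the two spaces $E_\ell$ accordingly. On these lines allow $\|b_\ell\|<R_0$, where $R_0$ is independent of $M_0$ and much larger than $\|U_{k_0}\|$ and $\|\chi U_{k_0}\|$.

On these two blocks $G$ vanishes for $|Q|\le M_0$. The proof of Lemma 5 then gives a factor $M_0^{-1/5}$ for interactions inside such a block. Fix $M_0$ large. All other interactions involving these blocks carry the factor $\delta$. So for large $\Delta$, (7) is again a contraction, and the conclusions of §4 hold. Formula (10) now applies to $U_{k_0}$.

Put $a_\ell=1$ on $\ell_0,\ell_0^*$, and $a_\ell=n_\ell^{-1/2}$ on the other resonant lines. We work with data satisfying

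$$\|b_{\ell_0}\|,\ \|b_{\ell_0^*}\|<R_0/10,\qquad\|b_\ell\|<C_1a_\ell\quad\text{on the other lines}.\tag{17}$$

The absolute constant $C_1$ is fixed in Lemma 10. By (C), $\sum\|b_\ell\|$ is bounded. Let $\mathcal M=3\langle u^2\rangle$. For $\ell\neq\ell'$ we have

$$\|\partial_{\ell'}F_\ell\|\le C\delta e^{-c|h(\ell)-h(\ell')|}a_\ell a_{\ell'},\qquad\|\partial_\mu F_\ell\|+\|\partial_\ell\mathcal M\|\le Ca_\ell.\tag{18}$$

To see this, note that without the factors $a$ these bounds follow from §4, on a domain whose size in each variable is fixed. In each expression, the part independent of $b_\ell$ is negligible by Lemma 6(b). Schwarz's lemma then supplies the factor $a_\ell$. Repeating the argument for $\ell'$ supplies $a_{\ell'}$. Nothing is needed on $\ell_0,\ell_0^*$. The estimates also hold for complex data, and with $C_1$ doubled.

By (8), $u$ differs by $O(\delta)$ in the sup norm from the sum of the functions produced by the individual $b_\ell$. Therefore

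$$\mathcal M(b)=\sum_\ell\mathcal M(b_\ell)+O(\delta)\tag{19}$$

on any part of the domain where $\sum\|b_\ell\|$ is bounded.

### 7.2 The equation on one line

Fix a resonant line $\ell\ne\ell_0,\ell_0^*$, and write $n=n_\ell$, $a=n^{-1/2}$. Fix the data on all other lines. Let $u^\circ$ be the function (7) obtained with $b_\ell=0$, and put

$$\mathcal V=3\bigl((u^\circ)^2-\langle(u^\circ)^2\rangle\bigr),\qquad V=\chi_0(200Q)\,\Pi_\ell\mathcal V .$$

For real odd data, $V(\theta)$ is real, even and $\pi$-periodic.

**Lemma 9.** *We have $\|V\|_{C^2}+\|\partial_\mu V\|_\infty\le C\delta$ and $\|\partial_{\ell'}V\|_\infty\le C\delta e^{-c|h(\ell)-h(\ell')|}a_{\ell'}$. For complex $b_\ell$ with $\|b_\ell\|\le2C_1a$,*

$$\|F_\ell-F^V(b_\ell)\|_2=o(a^3).\tag{20}$$

*Proof.* Use the coordinates of Lemma 6(b). By (11), the part of $V$ of degree $L$ in the data has only harmonics $0<|\kappa|\le CL/\Delta$. Its sup norm is $O(2^{-L})$. Bernstein's inequality gives $\|V\|_{C^2}\le C\sum_{L\ge\Delta/C}L^22^{-L}\le C\delta$. Cauchy's inequality gives the bound on $\partial_\mu V$.

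The proof of Lemma 5, using Lemma 3(a) for three vectors, applies to the bilinear expression defining $V$. Together with (8), it bounds $\partial_{\ell'}V$ by $C\delta e^{-c|h(\ell)-h(\ell')|}$. The factor $a_{\ell'}$ follows as in (18).

To prove (20), expand in $b_\ell$. Both $F_\ell$ and $F^V$ are within $O(\delta)$ of $F^0$ on a ball of fixed radius. So their terms of order at least three differ by $O(\delta a^3)$. The terms of orders zero and two vanish for $F^V$, and are negligible for $F_\ell$.

It remains to compare the linear terms. The derivative $y$ of $u$ at $b_\ell=0$, in a unit direction $w\in E_\ell$, is bounded and satisfies

$$y=\chi w-G\bigl(\mathcal Vy-6\langle u^\circ y\rangle u^\circ\bigr).\tag{21}$$

Truncate the Taylor series in the other data at degree $\sqrt n$, and apply (11). Up to negligible errors in the sup norm:

* the spectra of $u^\circ$ and $\mathcal V$ satisfy $\operatorname{dist}(\xi,n\Delta\mathbb Z)\le Cn^{-1/2}$;
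* the spectrum of $y$ satisfies $\operatorname{dist}(\xi,n\Delta\mathbb Z)\in[0.9,1.1]$.

In particular $\langle u^\circ y\rangle$ is negligible.

Let $\Pi$ project onto the points with $\xi=\eta$ and $1/2\le|\xi|\le2$. Since $\xi\equiv\eta\pmod{n\Delta}$, every other point in the truncated spectrum of $y$ has $|Q|\ge n\Delta/4$. As $\mathcal V$ is bounded, (21) gives
$$\|y-\Pi y\|_2\le C/(n\Delta)+C2^{-\sqrt n}=o(1/n).$$
The only frequencies in the truncated spectrum of $\mathcal V$ that join two points in the range of $\Pi$ are those of $V$. Hence $\Pi(\mathcal Vy)=V\Pi y+o(1/n)$ in $L^2$. It follows that, in $L^2$,

$$\Pi y=\chi w-GV\Pi y+o(1/n),\qquad \partial_\ell F_\ell\,w=(\mu-Q)w+\chi V\Pi y+o(1/n).$$

Without the errors, these equations define $(F^V)'(0)w$. Since $GV$ is small on $L^2$, the linear terms differ by $o(1/n)\|b_\ell\|=o(a^3)$. ∎

**Lemma 10.** *Let the other data be real and odd, let $\mu\in I_0$, and put $\rho=n\langle\sqrt{\mu+V}\rangle$. Suppose $j$ is odd and $\tau=\rho-j\in[9,31]$. Then $F^V$ has a real odd zero $\bar b$, depending continuously on $(\mu,V)$, with*

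$$\|\bar b\|\le C_1a/2,\qquad2\mathcal M(\bar b)=(8\tau+o(1))/n,\qquad\|(F^V)'(\bar b)^{-1}\|_{L^2\to L^\infty}\le Cn .$$

*The inverse is taken on odd functions.*

*Proof.* We solve $n^{-2}Y''+(\mu+V)Y+N(Y)=0$ by the Liouville substitution

$$\vartheta(\theta)=\frac n\rho\int_0^\theta\sqrt{\mu+V},\qquad Y=(\vartheta')^{-1/2}Z(\vartheta).$$

The substitution preserves oddness and $\pi$-antiperiodicity. The equation becomes

$$n^{-2}Z''+\mu_1Z+N(Z)+\mathcal P(Z)=0,\qquad\mu_1=\rho^2/n^2 .$$

Here $\mathcal P$ is the sum of a linear term of norm $O(\delta n^{-2})$ and a cubic term of norm $O(\delta)$.

Without $\mathcal P$, a solution is the plane wave $U_{jp}$ with parameter $\mu_1$. It has $\lambda=j^2/n^2$ and $\mu_1-\lambda=(2\tau+o(1))/n$, so its size is $O(a)$. By Lemma 7, the inverse of its linearization is $O(n)$. The perturbation is $o(a^3)$, its derivative is $o(a^2)$, and $N''=O(a)$. The contraction principle gives a solution $Z=U_{jp}+o(a)$, whose linearization still has inverse $O(n)$.

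Take $\bar b=\chi Y$, and fix $C_1$ so that $\|\bar b\|\le C_1a/2$. The inverse bound follows from (10), since $\|Gf\|_\infty\le C\sqrt n\|f\|_2$ on $E_\ell$. Finally $\chi\bar b=Y+G(VY+N(Y))=Y+o(a)$. So (12) gives the value of $\mathcal M$. ∎

### 7.3 Choosing the wave numbers

Number the remaining pairs of resonant lines $\{\ell_i,\ell_i^*\}$, $i\ge1$, so that $n_1\le n_2\le\cdots$. Symmetric data are determined by their real odd components $b_i=b_{\ell_i}$, $i\geq 0$. We construct nested compact intervals $I_J$, with $|I_J|\ge10/n_{J+1}$, having two properties.

**(a)** For $\mu\in I_J$ and arbitrary $(b_i)_{i>J}$ satisfying (17), the equations $F_0=\dots=F_J=0$ have a solution $(b_i)_{i\le J}$ satisfying (17). It is $C^1$ in $\mu$ and the free data. At this solution, $(\partial_{\ell_i}F_i)^{-1}$ has norm at most $Cn_i$ for $1\le i\le J$, and at most $Cj_0^2$ for $i=0$. The constant is independent of $J$.

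**(b)** Evaluate $\mathcal M$ at this solution with $b_i=0$ for $i>J$. Then
$$\sigma_J(\mu)=\mu-m-\mathcal M-\sum_{i>J}160/n_i$$
is nonnegative at the left endpoint of $I_J$ and nonpositive at the right endpoint.

The sum in (b) reserves the contribution of the future waves, each with $\tau$ about $20$.

*The case $J=0$.* The map $F_0$ is within $O(\delta)$ of $F^0$, together with its derivatives. The map $F^0$ has the zero $\chi U_{k_0}$, where the inverse of its derivative is $O(j_0^2)$ by (10) and Lemma 7. Contraction gives (a). By (19),
$$\sigma_0=\mu-s(\mu,1/\beta_0)+O(|m|+\varepsilon_0+\delta j_0^2).$$
The choice of $\beta_0$ gives (b).

*Dependence on the free data.* Assume (a). Differentiate the equations along a path of parameters, and put $x_i=a_i\|\dot b_i\|$. By (18), for $i\le J$,
$$x_i\le Cj_0^2\Bigl(|\dot\mu|+\delta\sum_{i'}e^{-cd_{ii'}}x_{i'}\Bigr).$$
Here $d_{ii'}$ is the least height distance between the two pairs. The matrix $(e^{-cd_{ii'}})$ has bounded row and column sums. Hence, uniformly in $J$,

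$$\sup_{i\le J}x_i\le Cj_0^2\Bigl(|\dot\mu|+\sup_{i>J}x_i\Bigr),\qquad\sum_{i\le J}x_i\le o(1)\sum_{i>J}x_i\quad\text{if }\dot\mu=0.\tag{22}$$

*The inductive step.* Put $\ell=\ell_{J+1}$, $n=n_{J+1}$ and $a=n^{-1/2}$. Form $V(\mu)$ and $\rho(\mu)$ from the solution in (a) with all free data zero. Lemma 9 and (22) give $dV/d\mu=o(1)$. Thus

$$\rho'=(\tfrac12+o(1))n .$$

Divide $I_J$ into equal intervals with length in $[10/n,20/n]$. By (b), one of them has $\sigma_J\ge0$ at its left endpoint and $\sigma_J\le0$ at its right endpoint. Call it $I_{J+1}$. Across this interval, $\rho$ increases by an amount between $4.9$ and $10.1$. We can therefore choose an odd $j$ such that $\tau=\rho-j$ satisfies

$$\tau\le19\ \text{ at the left endpoint},\qquad\tau\ge21\ \text{ at the right endpoint}.\tag{23}$$

Then $\tau\in[9,31]$ throughout $I_{J+1}$, and Lemma 10 provides $\bar b(\mu)$.

Insert the solution from (a) into $F_\ell$. Regard the result as a function of $b_{J+1}$, with $\mu$ and the later data as parameters. We compare it with the function in Lemma 9, in which the other data are frozen at the values used to define $V(\mu)$.

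Every free component has $a_i\|b_i\|\le C_1/n$. By (22), each solved component differs from its frozen value by at most $Cj_0^2/(na_i)$. By (18), these changes, including the one on $\ell^*$, alter $F_\ell$ by $O(\delta j_0^2a^3)$. With (20), the function is therefore within $o(a^3)$ of $F^V$ in $L^2$.

Its derivative is within $o(a^2)$ of $(F^V)'$. For the direct dependence on $b_\ell$, this follows from Cauchy's inequality. For the dependence through the other lines, it follows from (18) and (22).

We have $(F^V)''=O(a)$, and the inverse of $(F^V)'(\bar b)$ is $O(a^{-2})$. Contraction gives a locally unique zero $b_{J+1}=\bar b+o(a)$, which is $C^1$ in the parameters. At this zero, $(\partial_\ell F_\ell)^{-1}$ obeys twice the bound of Lemma 10. The earlier inverse bounds persist, since they were established for all free data satisfying (17). This proves (a) for $J+1$.

Now set the later data to zero. By (18) and the second estimate in (22), the change in the earlier components alters $\mathcal M$ by $o(1/n)$. Turning on $b_\ell$ and $b_{\ell^*}$ changes the error term in (19) by $o(1/n)$: its linear part is negligible, and the rest is $O(\delta a^2)$. Lemma 10 therefore gives

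$$\sigma_{J+1}=\sigma_J-\frac{8(\tau-20)+o(1)}n .$$

By (23), property (b) holds for $J+1$. This completes the induction.

*The limit.* By (b), choose $\mu_J\in I_J$ with $\sigma_J(\mu_J)=0$. Let $b^J$ be the corresponding solution with the free data zero. Each $E_\ell$ is finite-dimensional, and the bounds (17) are summable. So along a subsequence $\mu_J$ converges, and $b^J$ converges in the norm $\sum\|b_\ell\|$. The limit satisfies $F=0$ and $\mu-m-\mathcal M=0$.

The corresponding $u$ is continuous and symmetric, and solves (2) and (3). It is uniformly close to $U_{k_0}+U_{k_0}^*$, so it is time-dependent.

This proves $(*)$ in all three cases of Lemma 4, and hence Theorem 1. ∎
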